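# The size of tunneling between generic magnetic wells

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the order of magnitude of the eigenvalue splitting of the two-dimensional magnetic Laplacian $(-ih\nabla-\mathbf A)^2$ when the magnetic field is a generic symmetric double well. For almost every field of Gevrey class $s\ge1$, including the analytic class, the logarithm of the splitting is of order $-h^{-s/(2s-1)}$ for most $h$. For every smooth double well the splitting is $O(\exp(-M\sqrt{|\log h|/h}))$ for all $M$. For a generic smooth field this bound cannot be improved, and the splitting vanishes exactly along a sequence $h\to0$.

## 1. Introduction and results

Put $\lambda=1/h$ and consider, on $L^2(\mathbb R^2)$,
$$H=\Pi_1^2+\Pi_2^2,\qquad \Pi=-i\nabla-\lambda\mathbf A,\qquad \operatorname{curl}\mathbf A=B .$$
Thus $h^2H$ is the semiclassical magnetic Laplacian. We call $B\in C_b^\infty(\mathbb R^2)$ a *double well* if $B(-x)=B(x)$, if $0<b_0:=\inf B<\liminf_{|x|\to\infty}B$, and if $b_0$ is attained at exactly two points $\pm a$, both non-degenerate minima. For $s\ge1$ we write $B\in G^s$ if, for some $R$,
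$$|\partial^\nu B|\le R^{|\nu|+1}(|\nu|!)^s\quad\text{for all }\nu. \tag{1.1}$$

We take $\mathbf A$ odd, so that $H$ preserves the even and odd sectors. Let $E_+$ and $E_-$ be the bottoms of the spectrum in these sectors, with normalized eigenfunctions $u_\pm$. By Agmon estimates, the low eigenvalues in each sector agree up to $O(e^{-c\sqrt\lambda})$ with the Dirichlet eigenvalues of a small disc about $a$. By Helffer and Kordyukov [HK, Theorem 1.1], the first two are
$$\lambda b_0+c_0+o(1),\qquad \lambda b_0+c_1+o(1),\qquad c_0<c_1 . \tag{1.2}$$
So the gap between the two lowest eigenvalues of $H$ is $|w|$, where
$$w(\lambda)=E_--E_+ .$$
This gap measures tunneling and is invisible in the expansions of [HK].

### Previous results

Helffer and Mohamed [HM] proved Agmon estimates that give $w=O(e^{-c\sqrt\lambda})$, and raised the problem of finding the true size of purely magnetic tunneling (see [FGMR] for the history). For analytic single wells, Guedes Bonthonneau, Raymond and Vũ Ngọc [GRV] proved that eigenfunctions decay like $e^{-c\lambda}$.

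Asymptotic formulas with a factor $e^{-S\lambda}$ are known in two cases. Fournais, Morin and Raymond [FMR] treat radial wells. Fournais, Guedes Bonthonneau, Morin and Raymond [FGMR] treat fields with two reflection symmetries that are analytic in one variable, vary mildly, and have a suitable complex level curve joining the wells. To my knowledge no lower bound was known beyond these cases.

For *electric* wells in a constant magnetic field, Fefferman, Shapiro and Weinstein proved lower bounds for most values of the coupling [FSW1] and constructed examples without tunneling [FSW2]. A specially designed potential with infinitely many crossings was constructed in [BFG].

### New results

**Theorem 1 (all fields).** *Let $B$ be a double well and $O$ a neighborhood of $\{\pm a\}$. For every $M$ and all large $\lambda$,*
$$|w|+\sup_{x\notin O}|u_\pm(x)|\le \exp\big(-M\sqrt{\lambda\log\lambda}\big).$$
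*If $B\in G^s$, the right side can be replaced by $\exp(-c\lambda^{s/(2s-1)})$ for some $c>0$.*

The main results are the matching lower bounds. Given a double well $B_0\in G^s$, consider the random field
$$B=B_0+\delta\operatorname{curl}\sum_{k\in\eta\mathbb Z^2}\Xi_k\,e^{-|k|^{1/s}}\sin(k\cdot x), \tag{1.3}$$
where the $\Xi_k$ are independent and uniform in $[-1,1]^2$.

**Theorem 2 (almost every analytic or Gevrey field).** *Let $s\ge1$, let $B_0\in G^s$ be any double well, and let $\Omega$ be a disc whose closure avoids its two minima. There are $C,\eta_0>0$ with the following property. For $0<\eta\le\eta_0$ and $0<\delta\le\delta_0(\eta)$, the field (1.3) is a double well in $G^s$, and almost surely*
$$\exp\big(-C\lambda^{\frac s{2s-1}}\big)\le |w(\lambda)|\le\exp\big(-C^{-1}\lambda^{\frac s{2s-1}}\big)$$
*for all $\lambda\ge1$ outside a set of finite Lebesgue measure containing only finitely many integers. The same holds with $\sup_\Omega|u_+|$ in place of $|w|$.*

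The double wells form an open subset $\mathcal W$ of the Fréchet space of even functions in $C_b^\infty(\mathbb R^2)$, hence a Baire space.

**Theorem 3 (generic smooth fields).** *Let $M(\lambda)\to\infty$ arbitrarily slowly. For $B$ in a residual subset of $\mathcal W$, each of the inequalities*
$$w(\lambda)>e^{-M(\lambda)\sqrt{\lambda\log\lambda}},\qquad w(\lambda)<-e^{-M(\lambda)\sqrt{\lambda\log\lambda}}$$
*holds for arbitrarily large $\lambda$. The ground state changes parity infinitely often, and the lowest eigenvalue is double along a sequence $\lambda\to\infty$.*

In particular, a formula of the type $e^{-S/h}$ holds only on a meagre set of smooth fields, and the Helffer–Mohamed exponent is generically correct up to essentially a factor $\sqrt{|\log h|}$. Analytic fields, on the other hand, almost surely tunnel at the rate $e^{-\Theta(1/h)}$, whatever their shape. We do not identify the constant in the exponent.

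### Method

The mechanism is the sub-barrier scattering of Shklovskii and Efros [SE]; see also Erdős [E] on the role of analyticity. Heuristically, a hop of length $\ell$ costs $e^{-c\lambda\ell^2}$. Starting a new hop requires a Fourier mode of $B$ at frequency $\lambda\ell$, whose size is $e^{-(\lambda\ell)^{1/s}}$. Balancing the two gives the exponent $s/(2s-1)$.

The rates in Theorem 1 are those found for Bergman kernels by Christ [C2] and by Hezari and Xu [HX], and we borrow Christ's Taylor approximation argument. Christ [C1] also constructed smooth metrics with slowly decaying kernels.

For the lower bounds we maximize a weighted eigenfunction over both the position and the perturbation of the field. A Carleman estimate shows that one more scatterer would increase the maximum, unless the maximum is already at the target point (§5). Next, if $w$ were tiny for all perturbations, $u_+$ and $u_-$ would have nearly equal densities and currents (§6). Together these facts force the odd function $u_-/u_+$ to be nearly a unimodular constant along a path from a point to its opposite, which is impossible (§7).

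## 2. Upper bounds

We write $\mathbb D(x,r)$ for a disc, $\mathbb D_r=\mathbb D(0,r)$, and $\|\cdot\|_U$ for the $L^2(U)$ norm. Put $Z=\Pi_1+i\Pi_2$, and $Z_\phi=e^\phi Ze^{-\phi}$ for real $\phi$. Then
$$H=Z^*Z+\lambda B,\qquad [Z_\phi,Z_\phi^*]=2\lambda B-2\Delta\phi . \tag{2.1}$$
If $Hu=Eu$ with $0\le E\le C\lambda$, and $\zeta$ is a real cutoff, then
$$\langle (H-E)\zeta u,\zeta u\rangle=\|u\nabla\zeta\|^2,\qquad |u(x)|\le C_r\lambda\|u\|_{\mathbb D(x,r)} . \tag{2.2}$$
The second estimate follows from Kato's inequality.

The next lemma uses the classical chain of Laplace transformations (see Novikov and Veselov [NV]).

**Lemma 2.1.** *Let $b,V$ be holomorphic in the unit bidisc and real at real points, with real parts at least $\gamma>0$ and moduli at most $R$. Let $Z$ correspond to the field $b$ and a large coupling $\lambda=n$. If $(Z^*Z+nV)u=0$ in $\mathbb D_{1/2}$, then $\|u\|_{\mathbb D_{1/4}}\le e^{-cn}\|u\|_{\mathbb D_{1/2}}$, with $c=c(\gamma,R)>0$.*

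*Proof.* Define recursively
$$q_k=V+2kb-e_k,\qquad e_k=\frac1n\sum_{j<k}(k-j)\Delta\log q_j .$$
Let $K=\lfloor\varepsilon n\rfloor$, and for $x\in\mathbb C^2$ put $d_k(x)=\frac34-\frac14\sqrt{k/K}-|x|_\infty$. We claim that for suitable $C_0,\varepsilon$ and all $k\le K$, the function $q_k$ is holomorphic on $\{d_k>0\}$ and satisfies there
$$|e_k|\le\gamma k,\qquad|\nabla\log q_k|\le C_0d_k^{-1/2}.$$

Assume this for $j<k$. Cauchy's estimates give $|\nabla^i\log q_j|\le CC_0d_j^{1/2-i}$ for $i=2,3$. Moreover $d_j\ge d_k+(k-j)/\sigma$, where $\sigma=8\sqrt{kK}$. Hence for $p>0$,
$$\frac1n\sum_{j<k}(k-j)d_j^{-p-1}\le\frac{\sigma^2}n\int_0^1(d_k+y)^{-p}\,dy .$$
Taking $p=\frac12$ and $p=\frac32$ gives $|e_k|\le CC_0\varepsilon k$ and $|\nabla e_k|\le CC_0\varepsilon k\,d_k^{-1/2}$. For small $\varepsilon$ we get $\operatorname{Re}q_k\ge\gamma(k+1)$ and $|\nabla\log q_k|\le C+CC_0\varepsilon d_k^{-1/2}$. The claim follows by choosing $C_0$ large and then $\varepsilon$ small. In particular, $q_k$ is real and comparable to $k+1$ on $\mathbb D_{1/2}$.

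Put $Z_0=Z$, $u_0=u$, and
$$Z_{k+1}=q_k^{1/2}Z_kq_k^{-1/2},\qquad u_{k+1}=(nq_k)^{-1/2}Z_ku_k .$$
If $(Z_k^*Z_k+nq_k)u_k=0$, then $(Z_{k+1}Z_{k+1}^*+nq_k)u_{k+1}=0$. By (2.1), $[Z_{k+1},Z_{k+1}^*]=n(q_{k+1}-q_k)$. So $(Z_k^*Z_k+nq_k)u_k=0$ for every $k\le K$. Testing this equation against $\zeta^2u_k$ gives
$$\int\zeta^2nq_k\,(|u_k|^2+|u_{k+1}|^2)\le2\int\zeta|\nabla\zeta|(nq_k)^{1/2}|u_k||u_{k+1}| .$$
Thus the norm of either of $u_k,u_{k+1}$ on a disc is at most half the norm of the other on the concentric disc with radius larger by $C/\sqrt{n(k+1)}$.

Go up the chain for $K'=\lfloor\varepsilon'n\rfloor\le K$ steps and then come back down. This gains a factor $4^{-K'}$ and uses a total radius $C\sqrt{\varepsilon'}$, which is at most $\frac14$ for small $\varepsilon'$. ∎

For a rate $\kappa\in[\sqrt{\lambda\log\lambda},\lambda]$, put
$$N=\kappa^2/\lambda,\qquad \ell=\kappa/\lambda,\qquad k_0=\kappa N^{-s}. \tag{2.3}$$
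Note that $N=\kappa\ell=\lambda\ell^2$, and that $k_0=1$ when $\kappa=\lambda^{s/(2s-1)}$.

**Proposition 2.2.** *Let $Hu=Eu$ in an open set $U$, where $E\ge0$ and $B\ge E/\lambda+2\gamma$ on $U$. Assume one of the following.*

*(a) $|\partial^\nu B|\le R^{|\nu|+1}k_0^{|\nu|}(|\nu|!)^s$ on $U$. Here $B$ may depend on $\lambda$.*

*(b) $B\in C_b^\infty$ and $N=m\log\lambda$ for a fixed integer $m$.*

*Fix $d_0>0$. For large $\lambda$,*
$$|u(x)|\le e^{-c\kappa d}\|u\|_U\qquad\text{whenever } d=\operatorname{dist}(x,U^c)\ge d_0 .$$
*In (a), $c$ depends only on $s,R,\gamma,d_0$. In (b), it is independent of $m$.*

*Proof.* Let $r=\theta\ell\le d_0/10$, with $\theta$ a small constant, and suppose $\mathbb D(x_0,r)\subset U$. Let $b$ be the Taylor polynomial of $B$ at $x_0$, of degree $\lceil N\rceil-1$ in case (a) and $3m$ in case (b).

In case (a), since $k_0N^{s-1}\ell=1$, a Taylor term or remainder of order $i\le\lceil N\rceil$ is bounded at radius $r$ by $R(2^sR\theta)^i$. In case (b) the remainder is $O(\ell^{3m})$. So in both cases $|b-B(x_0)|\le\gamma$ on the complex bidisc of radius $r$, and $|B-b|\le e^{-N}$ on $\mathbb D(x_0,r)$.

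Rescale this disc to $\mathbb D_1$. The coupling becomes $n=\theta^2N$ and the eigenvalue becomes $E'=nE/\lambda$. Let $\tilde H$ correspond to $b$. In the radial gauges, $\tilde\Pi=\Pi-\beta$ with $|\beta|\le ne^{-N}$. Solve
$$(\tilde H-E')v=(\tilde H-H)u=-\tilde\Pi\cdot(\beta u)-\beta\cdot\Pi u,\qquad v\in H_0^1(\mathbb D_{1/2}).$$
By (2.1), $\tilde H-E'\ge c(\tilde H+n)$ on this space. With (2.2) this gives $\|v\|\le Cne^{-N}\|u\|_{\mathbb D_1}$. Apply Lemma 2.1 to $u-v$, with $V=b-E/\lambda$, and scale back:
$$\|u\|_{\mathbb D(x_0,r/4)}\le e^{-cN}\|u\|_{\mathbb D(x_0,r)} .$$

Let $U_y=\{\operatorname{dist}(\cdot,U^c)>y\}$. Squaring and integrating in $x_0$ gives $\|u\|_{U_{y+2r}}\le4e^{-cN}\|u\|_{U_y}$. Iterate, using $N/\ell=\kappa$, and apply (2.2). ∎

**Proof of Theorem 1.** The bounds on $u_\pm$ follow from (1.2) and Proposition 2.2. Let $\zeta$ be a smooth, odd, compactly supported function equal to $\pm1$ near $\pm a$. Then $\zeta u_\pm$ has the opposite parity to $u_\pm$, so (2.2) gives $E_\mp\le E_\pm+C\|u_\pm\nabla\zeta\|^2$. This bounds $|w|$. ∎

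## 3. The perturbation family

Put $r_0=|a|/10$. We treat two regimes together.

- **(G)** $s\ge1$, $\kappa=\lambda^{s/(2s-1)}$, and $\chi\equiv1$.
- **(S)** $s=2$, $\kappa=\sqrt{m\lambda\log\lambda}$ for a fixed integer $m\ge1000$, and $\chi\in G^2$ is radial, with $\chi=0$ for $|x|\le r_0$ and $\chi=1$ for $|x|\ge2r_0$.

We use the notation (2.3). In both regimes $1\le k_0\le\lambda$ and $\ell\ge\lambda^{-1/2}$. If $s>1$ then $\ell\le\lambda^{-c}$, and if $s=1$ then $\ell=1$.

Let $\omega(k)=(|k|/k_0)^{1/s}$, $\mathcal F=\{k\in\eta\mathbb Z^2:|k|\le\lambda^{s+1}\}$ and $\mathcal Q=([-1,1]^2)^{\mathcal F}$. For large $\lambda$ we have $\dim\mathcal Q\le\lambda^{2s+3}$. Fix $\epsilon\in[e^{-N},2e^{-N}]$ and set
$$\mathbf A_t=\mathbf A+\epsilon\chi\sum_{k\in\mathcal F}t_k\,e^{-\omega(k)}\sin(k\cdot x),\qquad t\in\mathcal Q . \tag{3.1}$$
At the given value of $\lambda$, we assume the following about $B=\operatorname{curl}\mathbf A$.

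**(H)** $B$ is even and satisfies (1.1). Outside the two discs $\mathbb D(\pm a,r_0)$, we have $B\ge \max(E_+,E_-)/\lambda+3\gamma$. In its sector, each of $E_\pm$ is a simple eigenvalue at distance at least $1/\lambda$ from the rest of the spectrum.

Write $w(t)$ for the signed splitting associated with $\mathbf A_t$.

**Main Proposition.** *There are $C,\eta_0>0$ such that, for $\eta\le\eta_0$ and $\lambda\ge\lambda_0(\eta)$, hypothesis (H) implies*
$$\max_{t\in\mathcal Q}|w(t)|\ge e^{-C\kappa}.$$

Here and in §§4–7, constants depend on the field only through $R,\gamma,a$. They may depend on the regime, but never on $\eta$ or $\lambda$. **We choose all other constants first, then $\eta$ small, then $\lambda$ large.** Note that $\lambda^C\le e^{CN}$.

For complex $t$ with $|t|_\infty<e^{N/2}$ we have $\|\mathbf A_t-\mathbf A\|_{C^1}\le\lambda^{-10}$. Hence, in each sector, $\|(H_t-H)(H-z)^{-1}\|=O(\lambda^{-7})$ on the circle $|z-E_\pm|=1/(2\lambda)$. The corresponding Riesz projections $\mathsf P_\pm(t)$ are holomorphic. Put $u_\pm(\cdot\,;t)=\mathsf P_\pm(t)u_\pm$. The diamagnetic inequality gives $\|v\|_\infty\le C\|(H+1)v\|$, so
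$$w(t)\text{ and }u_\pm(x;t)\text{ are holomorphic and bounded by }\lambda^2\text{ for }|t|_\infty<e^{N/2}. \tag{3.2}$$

For $t\in\mathcal Q$ we have $\frac12\le\|u_\pm(\cdot\,;t)\|\le1$, and the reduced resolvent $G$ in either sector has norm at most $2\lambda$. Since $|k|^ie^{-\omega(k)}\le(Ck_0)^i(i!)^s$, the field $B_t$ satisfies condition (a) of Proposition 2.2. Therefore
$$|u_\pm(x;t)|\le e^{-c\kappa(1+|x|)}\qquad\text{outside the discs }\mathbb D(\pm a,2r_0). \tag{3.3}$$

Once $t\in\mathcal Q$ is fixed, $H,\Pi,B$ refer to $\mathbf A_t$. For a trigonometric polynomial $\alpha=\sum_{k\in\mathcal F}\alpha_ke^{ik\cdot x}$, put
$$\|\alpha\|_\omega=\sum|\alpha_k|e^{\omega(k)} .$$
If $\alpha$ is a real odd vector field, let $\partial_\alpha$ be the derivative in $t$ that moves $\mathbf A_t$ in the direction $\chi\alpha$. Put
$$X_\alpha=\lambda(\chi\alpha\cdot\Pi+\Pi\cdot\chi\alpha),\qquad j[v]=2\operatorname{Re}(\bar v\,\Pi v).$$
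Then $\partial_\alpha H=-X_\alpha$. For the normalized ground state $v$ of either sector, perturbation theory gives
$$\partial_\alpha E=-\langle X_\alpha v,v\rangle=-\lambda\int\chi\alpha\cdot j[v],\qquad \partial_\alpha\mathsf P=GX_\alpha\mathsf P+\mathsf PX_\alpha G, \tag{3.4}$$
$$\tfrac12\partial_\alpha\partial_\beta E=\lambda^2\int\chi^2\alpha\cdot\beta\,|v|^2-\operatorname{Re}\langle GX_\alpha v,X_\beta v\rangle . \tag{3.5}$$

## 4. Four tools

**Lemma 4.1.** *Let $F$ be holomorphic and bounded by $\lambda^2$ for $|t|_\infty<e^{N/2}$, and let $S=\max_{\mathcal Q}|F|$.*

*(a) On $\mathcal Q$,*
$$|\partial_\alpha F|\le e^{2N}\|\alpha\|_\omega(S+e^{-\lambda^2}),\qquad |\partial_\alpha\partial_\beta F|\le e^{3N}\|\alpha\|_\omega\|\beta\|_\omega(S+e^{-\lambda^2}).$$

*(b) If $S\ge e^{-L\kappa}$ with $L\ge1$, then $|F|>e^{-2L\kappa}$ outside a subset of $\mathcal Q$ of relative measure at most $e^{-N/8}$.*

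*Proof.* For $r\le2$, the Taylor polynomial of degree $d$ approximates $F$ on $|t|_\infty\le r$ to within $2\lambda^2(re^{-N/2})^d$.

For (a), take $d=\lceil\lambda^2\rceil$. Markov's inequality for the polynomial, and Cauchy's for the remainder, bound the first and second partial derivatives by $\lambda^9(S+e^{-\lambda^2})$. The direction $\partial_\alpha$ has $\ell^1$-length at most $2e^N\|\alpha\|_\omega$.

For (b), take $d=\lceil6L\kappa/N\rceil\le7L\kappa/N$. The approximation error on $\mathcal Q$ is at most $e^{-2L\kappa}$. So the real or imaginary part $P$ of the Taylor polynomial satisfies $\max_{\mathcal Q}|P|\ge S/3$, while $|P|\le2e^{-2L\kappa}$ on $Y=\{|F|\le e^{-2L\kappa}\}$. The Brudnyi–Ganzburg inequality [BG] for real polynomials of degree $d$ on a convex body states that
$$\max_{\mathcal Q}|P|\le\big(4\dim\mathcal Q\cdot|\mathcal Q|/|Y|\big)^d\sup_Y|P| .$$
Hence $|Y|/|\mathcal Q|\le24\lambda^{2s+3}e^{-N/7}\le e^{-N/8}$. ∎

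For an integer $n\ge N$, put
$$\Lambda_n=k_0n^s,\qquad \varrho_n=n/\Lambda_n=\ell\,(N/n)^{s-1}.$$
Then $\omega(k)\le Cn$ for $|k|\le C\Lambda_n$. We write $\Pi^I$ for a product of $|I|$ factors $\Pi_1,\Pi_2$.

**Lemma 4.2.** *For $t\in\mathcal Q$, $u=u_\pm(\cdot\,;t)$ and $|I|\le4n$,*
$$|\Pi^Iu(x)|\le(C\Lambda_n)^{|I|}\sup_{\mathbb D(x,\varrho_n)}|u| .$$

*Proof.* Since $n$ can be replaced by $4n$, it suffices to treat $|I|\le n$. Use the radial gauge centered at $x$ and dilate by $\Lambda_n$. The disc becomes $\mathbb D_n$, the operator $\Pi$ becomes $\Lambda_n(-i\nabla-\mathbf a)$, and the equation takes the form $(\Delta-2i\mathbf a\cdot\nabla)u=a_0u$.

We have $\lambda/\Lambda_n^2\le1/n$, and $(k_0/\Lambda_n)^i(i!)^s\le i!\,n^{-i}$ for $i\le n$. So the derivatives of $\mathbf a$ and $a_0$ of order $i<n$ are bounded by $C^{i+1}i!\,n^{-i}$.

Let $M_k$ be the supremum on $\overline{\mathbb D}_{n-k}$ of the derivatives of $u$ of order $k$. Differentiate the equation $k$ times and apply the interior gradient estimate on unit discs. Since $\binom ki i!\,n^{-i}\le1$, we obtain
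$$M_{k+1}\le\sum_{i\le k}C^{i+1}M_{k-i}.$$
Thus $M_k\le C^kM_0$, with a larger $C$. By the same Leibniz estimate, each application of a component of $-i\nabla-\mathbf a$ costs one derivative and a constant factor. ∎

Let $\Gamma=(2\pi/\eta)\mathbb Z^2$, and write $|F|_1=|F|+|\nabla F|$.

**Lemma 4.3.** *Let $n\ge4$ and $K\ge1$, and let $F$ and its derivatives up to order $n$ decay exponentially. Then*
$$|F|_1(x)\le CK^3\Big(\max_{\xi\in\eta\mathbb Z^2,\,|\xi|\le K}|\hat F(\xi)|+(2/K)^n\max_{|\nu|=n}\|\partial^\nu F\|_{L^1}\Big)+\sum_{p\in\Gamma\setminus0}|F|_1(x+p).$$

*Proof.* Apply the Poisson formula $\sum_{\Gamma}F(x+p)=(\eta/2\pi)^2\sum_{\eta\mathbb Z^2}\hat F(\xi)e^{i\xi\cdot x}$ to $F$ and $\nabla F$. For $|\xi|>K$, integrate by parts $n$ times. ∎

**Lemma 4.4.** *Let $\mathcal A=\{r_1<|x-p|<r_2\}$, with $\lambda^{-2s}\le r_1\le r_2/4$. Let $\mathcal A'$ be the part of $\mathcal A$ where $|x-p|<2r_1$ or $|x-p|>0.9r_2$. If $\psi$ is harmonic on $\mathcal A$, $|\nabla\psi|\le\lambda^{s+2}$ and $0\le E\le C\lambda$, then for smooth $y$,*
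$$\|e^\psi y\|_{\mathcal A}\le\lambda^Ce^{C\lambda r_2^2}\big(\|e^\psi y\|_{\mathcal A'}+\|e^\psi(H-E)y\|_{\mathcal A}\big).$$
*The same holds for the disc $\mathbb D(p,r_2)$, with only the outer collar.*

*Proof.* Let $\phi=\psi+C_0\lambda|x-p|^2$. For $v\in C_c^\infty(\mathcal A)$, (2.1) gives
$$\|Z_\phi v\|^2\ge2\int(\Delta\phi-\lambda B)|v|^2,\qquad\|Z_{-\phi}^*v\|^2\ge2\int(\Delta\phi+\lambda B)|v|^2 .$$
Now $e^\phi(H-E)e^{-\phi}=Z_{-\phi}^*Z_\phi+\lambda B-E$. For large $C_0$ it follows that $\|e^\phi(H-E)v\|\ge\lambda\|e^\phi v\|$.

Apply this to $v=\zeta y$, with $\nabla\zeta$ supported well inside the collars. The weighted Caccioppoli inequality bounds $\|e^\psi[H,\zeta]y\|$ by $\lambda^C$ times the bracket in the statement. ∎

## 5. The eigenfunction cannot decay too fast for all $t$

Let $\mathcal C$ be a half circle centered at $0$ joining $a$ to $-a$.

**Proposition 5.1.** *Let $\mathcal K=\mathcal C$, or, in regime (G), let $\mathcal K$ be any single nonzero point. Let $\varrho=\lambda^{-s}$ if $s>1$, and let $\varrho\in(0,1)$ be fixed if $s=1$. There is $L\ge1$ such that for each $p\in\mathcal K$ some $x\in\mathbb D(p,\varrho)$ satisfies*
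$$\max_{t\in\mathcal Q}|u_+(x;t)|\ge e^{-L\kappa}.$$

*Proof.* **Step 1: an extremal pair.** Choose a smoothly bounded topological disc $U\supset\mathcal K\cup\overline{\mathbb D}(a,2r_0)$, with $0\notin\overline U$ and $\chi=1$ near $\overline U$. Take a fixed diffeomorphism $\overline U\to\overline{\mathbb D}_1$, and compose it with a Möbius map to get $\Phi_p$ with $\Phi_p(p)=0$.

Set $\phi=1-|\Phi_p|$ on $U$ and $\phi=0$ elsewhere. Uniformly in $p$, the function $\phi$ is Lipschitz, $\phi\ge c$ on $\mathbb D(a,2r_0)$, and on $U\setminus\{p\}$
$$c\le|\nabla\phi|\le C,\qquad|\nabla^2\phi(x)|\le C/|x-p| .$$

Let $D$ be a large constant. In Steps 1–3, $c$ and $C$ are independent of $D$. Choose $(x_0,t_0)$ maximizing
$$|u_+(x;t)|\,e^{D\kappa\phi(x)}\qquad\text{over }\mathbb R^2\times\mathcal Q .$$
Fix $t=t_0$, and put $u=u_+(\cdot\,;t_0)$ and $\mu=|u(x_0)|$. By (3.3), $\sup_{\mathbb D(a,2r_0)}|u|\ge c$. With (3.2) and maximality, this gives
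$$\phi(x_0)\ge c,\qquad\mu\ge e^{-D\kappa},\qquad|u(x)|\le\mu\, e^{CD\kappa|x-x_0|}. \tag{5.1}$$

We claim that, for large $D$,
$$|x_0-p|\le D^2\ell . \tag{5.2}$$
This is trivial for $s=1$. Let $s>1$ and suppose that (5.2) fails.

Put $\tau=D|\nabla\phi(x_0)|$, which is comparable to $D$, and $T=\tau N$. Use the complex coordinate $z=(x-x_0)/\ell$, rotated so that $\nabla\phi(x_0)$ points along the positive real axis. Maximality and Taylor's formula give
$$\max_{t\in\mathcal Q}|u_+(x;t)|\le\mu\,e^{N-T\operatorname{Re}z}\qquad(|z|\le1). \tag{5.3}$$

Let $\sigma_0=s/(2s-1)<1$, fix $\sigma\in(\sigma_0,1)$, and put
$$N'=\tau^{\sigma_0}N,\qquad n=\lceil\tau^\sigma N\rceil,\qquad\Lambda=\Lambda_n .$$
The ratios $N/N'$, $N'/n$ and $n/T$ are as small as we wish when $D$ is large. Comparing exponents of $\tau$ shows that
$$\tau\kappa\varrho_n\le N',\qquad\tau^s\lambda\varrho_n^2\le N',\qquad\tau^{2-s}N\le N'. \tag{5.4}$$

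**Step 2: a scatterer at $x_0$.** Let $d(x)=\operatorname{dist}(x,x_0+\Gamma)$ and
$$W(x)=\prod_{i=1,2}\cos^{2q}\big(\eta(x-x_0)_i/2\big),\qquad q=\lceil\tau^s\lambda\eta^{-2}\rceil .$$
For real $b,b'$ we have $|\cos(b+ib')|^2\le\exp(2b'^2-\sin^2b)$. Hence
$$|W(x+ix')|\le\exp\big(\tau^s\lambda(C|x'|^2-c\,d(x)^2)\big).$$
Shifting contours bounds the Fourier coefficients of $W$ by $\exp(-c|k|^2/(\tau^s\lambda))$. Since $\omega(k)=N(|k|/\kappa)^{1/s}$, this yields $\|W\|_\omega\le e^{CN'}$. Cauchy's estimate at radius $\varrho_n$, with (5.4), yields
$$|\partial^\nu W|\le(C\Lambda)^{|\nu|}e^{CN'}e^{-c\tau^s\lambda d^2}\qquad(|\nu|\le n).$$

For small $\eta$ we also have
$$|u(x)|\le\mu\exp\big(C\tau\kappa\,d(x)-c\kappa|x-x_0|\big).$$
Where $d(x)=|x-x_0|$ this follows from (5.1). Elsewhere $|x-x_0|\ge\pi/\eta$, and it follows from (3.3) and $\mu\ge e^{-D\kappa}$.

Put $F=\chi Wj[u]$. We combine these bounds with Lemma 4.2, (5.4) and the rule
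$$-i\partial_l(v_1\bar v_2)=(\Pi_lv_1)\bar v_2-v_1\overline{\Pi_lv_2}. \tag{5.5}$$
The Gaussian absorbs $e^{C\tau\kappa d}$ at the cost $e^{C\tau^{2-s}N}$. Thus for $|\nu|\le n$,
$$|\partial^\nu F|\le(C\Lambda)^{|\nu|}e^{CN'}\mu^2g,\qquad g(x):=\exp\big(-c\tau^s\lambda d(x)^2-c\kappa|x-x_0|\big).$$
Fix $r'=e^{-50}$. Since $s>1$, for large $D$ and small $\eta$ we have
$$g(x)\le e^{-4T-|x-x_0|}\qquad\text{for }|z|\ge r'. \tag{5.6}$$

Because the magnetic field is nonzero, the current cannot be small at $x_0$. Indeed $\operatorname{curl}(j[u]/|u|^2)=-2\lambda B$ near $x_0$, and $|\nabla|u|^2(x_0)|\le C\tau\kappa\mu^2$ by (5.1). As $W(x_0)=1$ and $\nabla W(x_0)=0$, we obtain $|F|_1(x_0)\ge\lambda^{-C}\mu^2$.

Apply Lemma 4.3 at $x_0$, with $K$ a large constant times $\Lambda$. The last two terms are $O(e^{CN'-n}\mu^2)$. So some $\xi\in\eta\mathbb Z^2$ with $|\xi|\le C\Lambda$ satisfies $|\hat F(\xi)|\ge\lambda^{-C}\mu^2$.

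For a suitable coordinate vector $e_l$ and phase $\vartheta$, set
$$\alpha^0=e_lW\cos(\xi\cdot x+\vartheta),\qquad\alpha(x)=\alpha^0(x)-\alpha^0(-x).$$
Then $\alpha$ is odd, with spectrum in $\mathcal F$. Since $j[u]$ is odd and $\omega$ is subadditive, (3.4) gives
$$|\dot E|\ge\lambda^{-C}\mu^2,\qquad\|\alpha\|_\omega\le e^{Cn},\qquad\text{where }\dot E:=\partial_\alpha E_+(t_0). \tag{5.7}$$
Moreover $X_\alpha u(x)=f(x)+f(-x)$, where $f=X_{\alpha^0}u$ satisfies
$$|f|\le e^{CN'}\mu g,\qquad|fu|\le e^{CN'}\mu^2g . \tag{5.8}$$

**Step 3: the scattered wave.** Let $y=\partial_\alpha u_+(\cdot\,;t_0)$. It solves
$$(H-E)y=X_\alpha u+\dot Eu . \tag{5.9}$$
By (3.4) and (5.8),
$$\|y\|+|\dot E|\le e^{Cn}\mu . \tag{5.10}$$
By Lemma 4.1(a), (5.3) and (5.7),
$$|y|\le e^{Cn}\mu\,e^{-T\operatorname{Re}z}\qquad(|z|\le1). \tag{5.11}$$
This is where maximality in $t$ is used.

On $|z|<1$ consider the harmonic weights
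$$\psi_0=T\Big(\tfrac14\operatorname{Re}(1+z)^2-\tfrac1{20}\Big),\qquad\psi=\psi_0+\tfrac T{200}\log|z| .$$
Note that $\operatorname{Re}(1+z)^2=2\operatorname{Re}z+2(\operatorname{Re}z)^2+1-|z|^2$. With $r=10^{-3}$, we have:

- $\psi\le\psi_0\le T$;
- $\psi_0\le T\max(0,\operatorname{Re}z)$ for $|z|\ge0.9$;
- $\psi\le0$ for $|z|\le2r'$;
- $\psi_0\ge T/7$ for $|z|\le2r$, and $\psi\ge T/7$ for $r\le|z|\le2r$.

First apply Lemma 4.4 to $u$ on the disc $|z|<1$, with weight $\psi_0$. On the collar, use (3.2) where $\operatorname{Re}z\le0$ and (5.3) where $\operatorname{Re}z>0$. This gives
$$\|e^{\psi_0}u\|_{\{|z|<1\}}\le e^{CN}. \tag{5.12}$$

Next apply the lemma to $y$ on $r'<|z|<1$, with weight $\psi$. The collar terms are at most $e^{Cn}\mu$, by (5.10) and (5.11). So is the source term, by (5.6), (5.8), (5.10) and (5.12). Therefore
$$\|y\|_{\{r<|z|<2r\}}\le e^{Cn-T/7}\mu .$$

Let $\zeta$ be a cutoff equal to $1$ on $|z|\le r$ and supported in $|z|<2r$. Pairing (5.9) with $\zeta u$ gives
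$$\langle y,[H,\zeta]u\rangle=\langle X_\alpha u,\zeta u\rangle+\dot E\int\zeta|u|^2 .$$
By (5.3) and Lemma 4.2, $\|[H,\zeta]u\|\le e^{Cn+2rT}\mu$. So the left side is $O(e^{Cn-T/8}\mu^2)$. By (5.6), (5.8) and (3.4),
$$\langle X_\alpha u,\zeta u\rangle=\langle f,u\rangle+O(e^{-T}\mu^2)=-\tfrac12\dot E\|u\|^2+O(e^{-T}\mu^2).$$
By (5.12), $\int\zeta|u|^2\le\frac1{16}$, whereas $\frac12\|u\|^2\ge\frac18$. Hence $|\dot E|\le e^{Cn-T/8}\mu^2$. For large $D$ this contradicts (5.7), which proves (5.2).

**Step 4: reaching the small disc.** Now fix $D$, and allow constants to depend on it. If $x_0\in\mathbb D(p,\varrho)$, we are done by (5.1). Otherwise apply Lemma 4.4 to $u$ on $\varrho/2<|x-p|<10D^2\ell$, with the weight
$$n'\log\big(2D^2\ell/|x-p|\big),\qquad n'=C'N .$$
By (5.1) and Lemma 4.2, $|u|\ge\mu/2$ on a disc of radius $e^{-CN}$ about $x_0$, where the weight is nonnegative. Also $|u|\le e^{CN}\mu$ on the whole annulus. Thus
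$$\mu\le e^{CN}\Big((4D^2\ell/\varrho)^{n'}\sup_{\mathbb D(p,\varrho)}|u|+4^{-n'}\mu\Big).$$
Choose $C'$ large enough to absorb the last term. In both cases $s=1$ and $s>1$ we have $N\log(4D^2\ell/\varrho)\le C\kappa$. Since $\mu\ge e^{-D\kappa}$, the proposition follows. ∎

## 6. The splitting controls density and current

For $t\in\mathcal Q$, let $v_\pm$ be the normalizations of $u_\pm(\cdot\,;t)$, and put
$$\rho=|v_-|^2-|v_+|^2,\qquad J=j[v_-]-j[v_+].$$

**Proposition 6.1.** *For each $\theta\in(0,1)$ there is $C_\theta$ with the following property. Fix $M\ge1$ and let $n=\lceil M\kappa\rceil$. If $\max_{\mathcal Q}|w|\le e^{-C_\theta n}$, then*
$$|\rho|+|\nabla\rho|+|J|\le\theta^n\qquad\text{for all }t\in\mathcal Q,\ |x|>2r_0 .$$

*Proof.* Let $\Lambda=\Lambda_n$. Then $n\le\Lambda\le C_M\lambda^{(s+1)/2}$, so all frequencies used below lie in $\mathcal F$. Powers of $\lambda$ are $e^{o(n)}$. By Lemma 4.2 and (3.3),
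$$\|\Pi^Iv_\pm\|\le\lambda^C(C\Lambda)^{|I|}\qquad(|I|\le4n).$$

Apply Lemma 4.3 to $\chi^2\rho$ and $\chi J$, using (5.5). The sum over $\Gamma\setminus0$ is $O(e^{-c\kappa/\eta})$ when $|x|\le1/\eta$. For larger $|x|$, the conclusion follows directly from (3.3) and Lemma 4.2. It therefore suffices to bound the Fourier transforms of $\chi^2\rho$ and $\chi J$ by $(\theta/2)^n$ at all $\xi\in\eta\mathbb Z^2$ with $|\xi|\le C_1\Lambda$, for some $C_1=C_1(\theta)$. From now on constants may depend on $\theta$.

The field $\chi J$ is odd. For $\alpha=e_l\sin(\xi\cdot x)$ we have $\partial_\alpha w=-\lambda\int\chi\alpha\cdot J$ and $\|\alpha\|_\omega\le e^{Cn}$. Lemma 4.1(a) gives the required bound if $C_\theta$ is large.

To reach the even function $\chi^2\rho$, we use second derivatives in rapidly oscillating directions. For $k\in\eta\mathbb Z$ much larger than $\Lambda$, take
$$\alpha=e_2\sin(kx_1+\xi\cdot x),\qquad\beta=e_2\sin(kx_1).$$
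Let $v$ be either of $v_\pm$. Since $\Pi_2$ commutes with $e^{ikx_1}$,
$$X_\alpha v=\sum_\pm e^{\pm ikx_1}f_\pm,\qquad X_\beta v=\sum_\pm e^{\pm ikx_1}g_\pm .$$
Here $f_\pm,g_\pm$ do not depend on $k$, and $\|\Pi^If_\pm\|+\|\Pi^Ig_\pm\|\le\lambda^C(C\Lambda)^{|I|}$ for $|I|\le3n$.

Put $L_\pm=H-E\pm2k\Pi_1$, so that $(H-E)e^{\pm ikx_1}=e^{\pm ikx_1}(k^2+L_\pm)$. Define
$$Y=\sum_\pm e^{\pm ikx_1}\sum_{l=0}^{n-1}(-1)^lk^{-2l-2}L_\pm^lf_\pm .$$
Call a quantity *negligible* if it is at most $\lambda^C(C\Lambda/k)^n$. The sum telescopes, and $(H-E)Y-X_\alpha v$ is negligible in $L^2$. Hence, up to a negligible error,
$$\langle GX_\alpha v,X_\beta v\rangle=\langle Y,X_\beta v\rangle-\langle Y,v\rangle\langle v,X_\beta v\rangle .$$
Every integral containing $e^{\pm ikx_1}$ or $e^{\pm2ikx_1}$ is negligible, by $n$ integrations by parts using (5.5). What remains is a polynomial in $1/k$ of degree at most $2n$, with no constant term. Similarly, $\alpha\cdot\beta$ can be replaced by $\frac12\cos(\xi\cdot x)$ in (3.5). Subtracting the formulas for the two sectors, we get
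$$\big|\partial_\alpha\partial_\beta w-P(1/k)\big|\le\lambda^C(C\Lambda/k)^n,\qquad\deg P\le2n,\qquad P(0)=\lambda^2\,\widehat{\chi^2\rho}(\xi).$$

Let $K=C_2\Lambda$. Choose $2n+1$ values of $k$ in $\eta\mathbb Z\cap[K,2K]$, separated by at least $K/(4n)$. Their reciprocals are at most $1/K$ and are separated by at least $1/(16nK)$. Lagrange interpolation gives
$$|P(0)|\le\frac{(32n)^{2n}}{(2n)!}\max|P(1/k)|\le(16e)^{2n}\max|P(1/k)| ,$$
where the maximum is over these values. By Lemma 4.1(a),
$$|\widehat{\chi^2\rho}(\xi)|\le e^{C_3n}\big(\max_{\mathcal Q}|w|+e^{-\lambda^2}\big)+\lambda^C(C/C_2)^n .$$
Here $C_3$ depends on $C_2$, and $C$ does not. Choose $C_2$ large, then $C_\theta$ large. ∎

## 7. Proof of the Main Proposition

The next lemma allows us to pass through zeros of the eigenfunctions.

**Lemma 7.1.** *There is an absolute constant $C$ such that all complex polynomials $P,Q$ of degree at most $n$ satisfy*
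$$|P(0)Q(1)-P(1)Q(0)|\le C^n\max_{[0,1]}|PQ'-QP'| .$$

*Proof.* Let $\delta$ be the maximum on the right. Then $|PQ'-QP'|\le C^n\delta$ on $|z|\le2$. We may assume $S=\max_{|z|\le2}|P|>0$.

For each root $z_i$ of $P$ we have $\int_1^2\log\frac{|r-|z_i||}{2+|z_i|}\,dr\ge-C$. So there is $r\in(1,2)$ with $|P|\ge C^{-n}S$ on $|z|=r$. Integrating $(Q/P)'$ along this circle gives a constant $b$ such that $|Q-bP|\le C^n\delta/S$ on the circle, and hence inside it. Replacing $Q$ by $Q-bP$ does not change the left side of the asserted inequality. ∎

Let $\theta<\min(1,r_0)$ and $M$ be constants, fixed below, and put $n=\lceil M\kappa\rceil$. Suppose that $\max_{\mathcal Q}|w|\le e^{-C_\theta n}$. We derive a contradiction.

Fix $t\in\mathcal Q$ and a segment $[x,x']\subset\{|x|>2r_0\}$ of length at most $\theta\varrho_n$, parametrized by $[0,1]$. Let $f,g$ be the restrictions of $v_+,v_-$ to the segment, in a gauge where the tangential component of $\mathbf A_t$ vanishes. Since $2\bar v\Pi v=j[v]-i\nabla|v|^2$, Proposition 6.1 shows that $|f|^2-|g|^2$ and $\bar ff'-\bar gg'$ are $O(\theta^n)$.

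The Wronskian $\mathsf W=fg'-gf'$ satisfies
$$\bar f\,\mathsf W=(|f|^2-|g|^2)g'+g(\bar gg'-\bar ff'),\qquad\bar g\,\mathsf W=(|f|^2-|g|^2)f'+f(\bar gg'-\bar ff').$$
Hence $|\mathsf W|^2\le\lambda^C\theta^n$. By Lemma 4.2, $f$ and $g$ are within $\lambda^C(C\theta)^n$ of their Taylor polynomials of degree $n$, in $C^1[0,1]$. Lemma 7.1 now gives
$$|v_+(x)v_-(x')-v_+(x')v_-(x)|\le\lambda^C(C\sqrt\theta)^n\le e^{-n}. \tag{7.1}$$
The last inequality fixes $\theta$, independently of $M$.

Let $L$ be given by Proposition 5.1 for $\mathcal K=\mathcal C$, taking $\varrho=\theta/3$ when $s=1$. Put $M=5L$. Then $\varrho\le\theta\varrho_n/3$, because $\varrho_n=1$ for $s=1$ and $\varrho_n\ge c\lambda^{-s/2}$ for $s>1$.

Subdivide $\mathcal C$ into $I\le\lambda^s$ arcs of length at most $\theta\varrho_n/3$. Proposition 5.1 provides points $x_0,\dots,x_I$ near the subdivision points, with
$$|x_{i+1}-x_i|\le\theta\varrho_n,\qquad\max_{t\in\mathcal Q}|u_+(x_i;t)|\ge e^{-L\kappa}.$$
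Since $u_+$ is even, we may take $x_I=-x_0$.

As $(I+1)e^{-N/8}<1$, Lemma 4.1(b) gives a single $t$ for which $|v_+(x_i)|\ge e^{-2L\kappa}$ for all $i$. By (7.1),
$$\Big|\frac{v_-}{v_+}(x_I)-\frac{v_-}{v_+}(x_0)\Big|\le Ie^{-n+4L\kappa}=o(1).$$
But $v_-/v_+$ is odd, so the left side equals $2|v_-(x_0)/v_+(x_0)|$. By Proposition 6.1 this is $2+o(1)$, a contradiction. ∎

## 8. Proofs of Theorems 2 and 3

**Proof of Theorem 2.** Use regime (G), with $\pm a$ the minima of $B_0$. For $\delta\le\delta_0(\eta)$, all realizations of (1.3) are double wells close to $B_0$, and they satisfy (1.1) with $R$ independent of $\eta$. The upper bounds follow from §2.

Let $\mathcal G_\lambda$ be the event that (H) holds with $4\gamma$ and $2/\lambda$ in place of $3\gamma$ and $1/\lambda$. Take $\gamma$ small, depending only on $B_0$. By (1.2), each realization belongs to $\mathcal G_\lambda$ for all sufficiently large $\lambda$.

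Fix a large $\lambda$ and condition on the $\Xi_k$ with $k\notin\mathcal F$. Choose $\epsilon\in[e^{-N},2e^{-N}]$ so that $\delta/\epsilon$ is an integer. The cube of the remaining coefficients $\delta\Xi_k$ is then tiled by translates of $\epsilon\mathcal Q$, and each tile is a family (3.1).

If a tile meets $\mathcal G_\lambda$, its center satisfies (H), because the potentials in one tile differ by $O(\lambda^{-10})$ in $C^1$. On such a tile, apply the Main Proposition, and Proposition 5.1 with $\mathbb D(p,\varrho)\subset\Omega\setminus\{0\}$. Then apply Lemma 4.1(b) to $w(t)$ and to $u_+(x;t)$. Summing over the tiles gives
$$\mathbb P\Big(\mathcal G_\lambda\cap\big\{\min(|w|,\ \sup\nolimits_\Omega|u_+|)\le e^{-C\kappa}\big\}\Big)\le2\exp\big(-\tfrac18\lambda^{1/(2s-1)}\big).$$
The right side is integrable in $\lambda$ and summable over the integers. Fubini's theorem and the Borel–Cantelli lemma finish the proof. ∎

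**Proof of Theorem 3.** We first note that $E_\pm$ are continuous in $(B,\lambda)$ wherever
$$E_\pm<\lambda\liminf_{|x|\to\infty}B . \tag{8.1}$$
They are upper semicontinuous by the variational principle, so (8.1) is an open condition. Under it, Agmon's estimate bounds $\||x|u_\pm\|$ locally uniformly. In the radial gauge $|\lambda\mathbf A-\lambda'\mathbf A'|\le|x|\,\|\lambda B-\lambda'B'\|_\infty$. Using the eigenfunctions of each operator as trial functions for the other gives continuity.

Let $\mathcal U_n^\pm$ be the set of $B\in\mathcal W$ for which some $\lambda>n$ satisfies (8.1) and $\pm w>e^{-M(\lambda)\sqrt{\lambda\log\lambda}}$. These sets are open. We show that they are dense.

By Gaussian convolution, $G^1\cap\mathcal W$ is dense in $\mathcal W$. Fix $B\in G^1\cap\mathcal W$ and an integer $l\ge2$. Use regime (S) with $m=1000+3l$. Hypothesis (H) holds for large $\lambda$, by (1.2). The Main Proposition gives a field $B'=\operatorname{curl}\mathbf A_t$ with
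$$|w(B')|\ge e^{-C\sqrt{\lambda\log\lambda}},\qquad\|B'-B\|_{C^l}\le\lambda^{-1},\qquad B'=B\text{ on }\mathbb D_{r_0}.$$

To reverse the sign of $w$, insert one flux quantum at the origin:
$$\mathbf A''=\mathbf A_t+\lambda^{-1}\chi(8x)\nabla\arg x,\qquad B''=\operatorname{curl}\mathbf A''.$$
Then $\mathbf A''$ is smooth and odd, and $\|B''-B\|_{C^l}=O(\lambda^{-1})$. On $|x|>r_0/4$ the two operators are conjugate by multiplication by $e^{i\arg x}$, which exchanges even and odd functions.

On $\mathbb D_{r_0}$ both $B'$ and $B''$ are bounded in $G^2$, uniformly in $\lambda$. Proposition 2.2, with rate $\lambda^{2/3}$, shows that their eigenfunctions with energy $\lambda(b_0+o(1))$ are $O(e^{-c\lambda^{2/3}})$ on $\mathbb D_{2r_0/3}$. Multiply the sector ground states of $B'$ by $\chi(3x)e^{i\arg x}$ and use (2.2). This gives $E_\mp(B'')\le E_\pm(B')+O(e^{-c\lambda^{2/3}})$. The reverse inequality then follows in the same way. Hence
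$$w(B'')=-w(B')+O(e^{-c\lambda^{2/3}}).$$

Since $M(\lambda)\to\infty$, for large $\lambda$ one of $B',B''$ lies in $\mathcal U_n^+$ and the other in $\mathcal U_n^-$. As $l$ is arbitrary, both sets are dense.

So $\bigcap_n(\mathcal U_n^+\cap\mathcal U_n^-)$ is residual. For $B$ in this set, both inequalities of the theorem hold for arbitrarily large $\lambda$. Since $w$ is continuous for large $\lambda$, it vanishes along a sequence $\lambda\to\infty$. By (1.2), the lowest eigenvalue has multiplicity exactly two at these points. ∎
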